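\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\def\FF{{\mathbb F}}
\def\eps{\epsilon}
\def\cD{{\mathcal D}} \def\cF{{\mathcal F}}
\def\cG{{\mathcal G}} \def\cP{{\mathcal P}}
\def\CL#1{\left\lceil{#1}\right\rceil}
\def\FL#1{\left\lfloor{#1}\right\rfloor}
\def\len{{\rm len}}
\def\step#1{\smallskip\noindent{\it #1.}}

\title{Parity Edge-Coloring of Binary Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tree is {\it binary} if its maximum degree is at most 3 and {\it equitable}
if its partite sets have equal size. Havel conjectured in 1984 that every
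equitable binary tree with $2^k$ vertices is a spanning tree of the hypercube
$Q_k$. We prove this for all sufficiently large $k$.

Let $p(G)$ be the least number of colors in an edge-coloring of $G$ such that
every nontrivial path uses some color an odd number of times. The main result
determines $p(T)$ for all but finitely many binary trees $T$: the value is
$1+\CL{\lg a}$, where $a$ is the size of the larger partite set.
\end{abstract}

\section{Introduction}

A {\it parity edge-coloring} of a graph $G$ is an edge-coloring under which
every nontrivial path uses some color an odd number of times. Bunde, Milans,
West, and Wu~\cite{BMWW} introduced $p(G)$, the least number of colors in such
a coloring, in order to study the subgraphs of hypercubes. For trees the two
subjects coincide: a tree $T$ is a subgraph of $Q_k$ exactly when
$p(T)\le k$~\cite{HM,BMWW}. Deciding whether this holds is
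NP-complete~\cite{WC}. Among the questions in~\cite{BMWW} are how large $p(T)$
can be for trees of given order and maximum degree, and whether it can be
computed quickly when the degree is bounded.

The central case is that of {\it binary trees}, meaning trees with maximum
degree at most 3. A spanning tree of $Q_k$ must be {\it equitable}; that is,
its partite sets must have equal size. Havel~\cite{Havel} conjectured that for
binary trees there is no other obstruction. We prove his conjecture for all but
finitely many $k$.

\begin{theorem}\label{main}
If $k$ is sufficiently large, then every equitable binary tree with $2^k$
vertices is a spanning tree of $Q_k$.
\end{theorem}

This answers both questions above for large trees with maximum degree 3.

\begin{corollary}\label{formula}
If $T$ is a binary tree with $n$ vertices, where $n$ is sufficiently large, and
the larger partite set of $T$ has size $a$, then $p(T)=1+\CL{\lg a}$. The
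maximum over these trees is $1+\CL{\lg\FL{(2n+1)/3}}$, and $p$ is computable in
linear time on binary trees.
\end{corollary}
\begin{proof}
Let $k=1+\CL{\lg a}$. The partite sets of $Q_{k-1}$ are too small to hold $T$.
A largest partite set of a tree has average degree less than 2, so we can
enlarge the other partite set by attaching a leaf without creating a vertex of
degree 4. Repeat until both have size $2^{k-1}$, and apply Theorem~\ref{main}.
Counting edges shows that the smaller partite set has size at least $(n-1)/3$,
and caterpillars achieve $\CL{(n-1)/3}$. The finitely many small trees can be
kept in a table.
\end{proof}

Havel's conjecture was known for special families, chiefly caterpillars of
several kinds \cite{HL,BMUW,RS}. Results for arbitrary binary trees either
enlarge the cube or let edges stretch. Wagner~\cite{Wag} embedded every
$n$-vertex binary tree in a hypercube with $O(n\log n)$ vertices. Bhatt, Chung,
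Leighton, and Rosenberg~\cite{BCLR} used the smallest hypercube with enough
vertices, but allowed adjacent vertices to lie a bounded distance apart; Monien
and Sudborough~\cite{MS} obtained distance 5.

The conjecture leaves no room in two respects. Every vertex of the cube must be
used, and the tree may be barely deep enough to cross the cube. For example,
join the roots of two complete binary trees with $2^{k-1}-1$ vertices, and
lengthen one branch of each by an edge. Each root then has only one vertex at
distance $k$, which must go to the antipode of its image.

Section~\ref{limbs} shows how to spread a tree evenly over subcubes while
consuming only one level of the tree per coordinate. It uses repeated
bisection, as do \cite{BCLR,Wag}, together with the embedding method of
Friedman and Pippenger~\cite{FP}. Section~\ref{hamming} cuts most of the tree
into bounded pieces and prepares a tiling by these pieces that is periodic with
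respect to a Hamming code; the quotient is the bicanonically colored complete
bipartite graph of~\cite{BMWW}. Section~\ref{corner} covers the vertices near
the antipode, and Section~\ref{rest} places the pieces. Section~\ref{match}
fills the remaining holes with leaves and short paths held in reserve. This
last step follows the general plan of absorption~\cite{RRS} and uses the
familiar alternative between many leaves and many bare paths~\cite{Kri}. For
Hoeffding's inequality and the Lov\'asz Local Lemma, see~\cite{AS}.

\section{Limbs and Labels}\label{limbs}

We identify $V(Q_d)$ with $\FF_2^d$ and write $e_j$ for the unit vector in
direction $j$. The {\it weight} of a vector is its number of 1s, and its
{\it parity} is the parity of its weight. For a set $B$ of coordinates, $Q_B$
is the subcube of vectors that are zero outside $B$. We write $\partial W$ for
the set of edges leaving a vertex set $W$. By Harper's theorem~\cite{Har},
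every nonempty $W\subseteq V(Q_d)$ induces at most $\frac12|W|\lg|W|$ edges.
Equivalently,
\begin{equation}\label{iso}
|\partial W|\ge |W|\lg(2^d/|W|).
\end{equation}

\begin{lemma}\label{online}
Suppose that a tree grows from a root by repeated addition of leaves, never
having more than $R$ vertices or a vertex of degree more than $D$. If
$d\ge(D+2)\lg(2(D+2)R)$, then it can be embedded in $Q_d$ as it grows, with the
root at $0$ and without moving earlier vertices.
\end{lemma}
\begin{proof}
Friedman and Pippenger~\cite{FP} proved that such a leaf-by-leaf embedding
exists in any graph where $|N(W)|\ge(D+1)|W|$ whenever $|W|\le2R-2$. In $Q_d$,
the set $Y=W\cup N(W)$ induces at least $d|W|/2$ edges, so $d|W|\le|Y|\lg|Y|$.
This gives the required expansion. Translate to put the root at $0$.
\end{proof}

In this section we extend a partial embedding $\phi$ of a forest with maximum
degree at most 3 into $Q_d$. Vertices in the image are {\it used}. At most
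$2^d$ vertices remain to be embedded. We keep track of a bounded number of
{\it measures}, each of which counts the vertices in some fixed set. Let
$c=100$, and let $C$ be a sufficiently large constant, depending on the number
of measures.

\begin{definition}
Fix a coordinate, called the {\it axis}. A {\it site} is an edge of $Q_d$ in
that direction. A {\it limb} at a site is a union of components of the
unembedded forest that is joined to the embedded part by one or two edges,
whose embedded ends are distinct vertices of the site. If both edges enter the
same component, then the path between them must have an even number of
vertices.

To {\it advance} a limb in direction $j$, set $\phi(u)=\phi(v)+e_j$ for each
joining edge $vu$, where $v$ is the embedded end.
\end{definition}

An advance embeds at most two vertices at a new site. Each has at most two
unembedded neighbors, and at most one component is adjacent to both. Hence what
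remains of the limb forms at most two limbs at the new site.

\begin{lemma}\label{break}
Let a limb be advanced to a site $q$, and let $B$ be a set of $c$ coordinates
other than the axis. If nothing else in $q+Q_B$ is used, then we can embed at
most $c$ further vertices there so that at most $c$ limbs remain, each with at
most half the vertices of the original limb.
\end{lemma}
\begin{proof}
Choose a vertex $v$ of the limb whose deletion leaves components with at most
half its vertices. Take the smallest subforest that contains $v$ and the
vertices just embedded and connects those of them lying in the same component.
It consists of at most three edge-disjoint paths whose ends are these vertices
or a branch vertex. From each path with at least nine edges, delete an even
number of consecutive vertices, leaving three or four edges at each end, and
bridge the gap by a {\it link}. If two vertices were just embedded, then link
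them as well.

The resulting graph is connected and bipartite, with at most 25 edges and at
most one cycle, and the links form a matching. Contract the links. If the cycle
becomes odd, then also contract an edge of it that meets no link; such an edge
exists, since any two links on the cycle are separated by at least three edges.
The contracted graph is a tree or an even cycle with trees attached, so it
embeds in $Q_B$. Send its vertices to the corresponding sites of $q+Q_B$,
placing each original vertex within its site according to parity. Each
remaining component has one embedded neighbor or is attached to the two ends of
a link, so it is a limb.
\end{proof}

To keep limbs apart, we reserve a set $\Lambda$ of coordinates on which all
their sites are initially zero. We use $c$ of these coordinates for
Lemma~\ref{break}. The projection of a site on the others is its {\it label}.
The labels form a growing tree with root $0$ and degrees at most $c+1$,
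embedded by Lemma~\ref{online}. Thus $O(\lg R)$ coordinates suffice for $R$
labels. To {\it renew} a limb, add a child to the label of its site and advance
the limb to the site with that label. A set of limbs is {\it tidy} if each site
carries at most two of them and the labels of their sites are distinct leaves
of the label tree.

Given $N$ limbs with at most $c$ at each site, we first make them tidy. Advance
them so that limbs at the same site receive different children of the root.
Number the original limbs, and perform $\CL{\lg N}$ further rounds of advances
in a 4-ary tree of labels. In each round, the choice of child records one bit
of the original number and which of the two limbs at a site is moving. This
uses $O(N^2)$ labels and vertices and leaves $O(N^2)$ limbs. The following
operations preserve tidiness.

\step{Halving a site} Renew its limbs, apply Lemma~\ref{break} at their new
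sites, and renew all resulting limbs. This uses $O(1)$ labels and vertices.

\step{Shifting a site in direction $j$} Advance its larger limb in direction
$j$ and renew the resulting limbs. Renew the other limb, and repeat the
operation at its new site. There are at most $d+1$ rounds. We shift only when
the label of the site has been used with just one value of coordinate $j$, so
no collision occurs. The vertices embedded and the labels used do not depend
on~$j$.

\step{Selecting} Given numbers $x_q\in[0,1]$ for the sites $q$, we can halve
$O(d)$ sites and then select a set of sites whose total in each measure $\mu$
is $\sum x_q\mu(q)+O(d)$. Indeed, linear dependence lets us change the $x_q$,
preserving these sums, until only $O(1)$ of them lie strictly between 0 and 1.
Halve those sites, pass their values to the new sites, and repeat. After $d+1$
rounds no fractional value remains.

\begin{lemma}\label{move}
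Consider at most $N$ limbs, at most $c$ per site, all zero on $\Lambda$. Let
$g,w\ge1$ and $K=(Ng)^2d^{Cw}$, and suppose that $|\Lambda|\ge C\lg K$. By
embedding at most $K$ vertices, we can replace the limbs with at most $K$
limbs, at most two per site, in $g$ groups that share each measure equally up
to error $K$, and move each group along a prescribed walk of length at most $w$
avoiding $\Lambda$ and the axis.

Each newly used site is nonzero on $\Lambda$, and elsewhere it is displaced
from its original site by an initial segment of the walk. The final sites are
displaced by the whole walk. Changing a walk without changing its length merely
translates the final sites of that group.
\end{lemma}
\begin{proof}
Make the limbs tidy, select the groups one at a time, and shift every site of a
group once for each step of its walk. Each step multiplies the number of limbs
by $O(d)$.
\end{proof}

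A factor $d$ per step is too costly for crossing the whole cube. The next lemma
avoids it. A {\it down-set} in $Q_B$ is a nonempty set closed under changing 1s
to 0s.

\begin{lemma}\label{spread}
Let $B,B',\Lambda$ be disjoint sets of coordinates avoiding the axis, and let
$\cD$ be a down-set in $Q_B$. Consider at most $N$ limbs, at most $c$ per site,
all zero on $B\cup\Lambda$, where $|\Lambda|\ge C\lg(Nd)$. We can extend the
embedding so that for each $(x,x')\in\cD\times Q_{B'}$, the number of limbs
whose sites project to $(x,x')$ is at most
\[K_x=C\bigl(N^22^{|x|}/|\cD|+d^3\bigr),\]
where $|x|$ is the weight of $x$. There are at most two limbs per site, and the
limbs over $(x,x')$ have an equal share of each measure up to error $2dK_x$.
Each newly used site is nonzero on $\Lambda$, projects into $\cD$, and agrees
with its original site outside $B\cup B'\cup\Lambda$.
\end{lemma}
\begin{proof}
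Make the limbs tidy. We process the coordinates $j$ of $B\cup B'$ in turn, each
time dividing the current set of limbs by the value of coordinate $j$. The two
parts then continue separately, each with its own copy of the label tree. They
cannot collide, since coordinate $j$ never changes again.

Suppose that the current set has $N'$ limbs. If $j\in B$, then let $\rho$ be
the fraction with a 1 in coordinate $j$ among the members of $\cD$ that agree
with the values fixed so far. Since $\cD$ is a down-set, $\rho\le1/2$. If
$j\in B'$, then let $\rho=1/2$. Assign the value $\rho$ to each limb. The values
are nonnegative and sum to at most 1 at each site. Subject to these conditions,
preserve the weighted sums giving the number of limbs and each measure,
separately for the two values of coordinate $j$. At a vertex of the resulting
polytope, the values are integral at all but $O(1)$ sites.

At the exceptional sites, renew the limbs, select according to their values,
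and shift the selected sites in direction $j$. At every other site, advance the
limb with value 1, if there is one, in direction $j$ without changing its
label. Both parts are now tidy.

For $j\in B$, the two parts receive the shares $1-\rho$ and $\rho$ of each
measure, and they have at most $(1-\rho)N'+O(d^2)$ and $2\rho N'+O(d^2)$ limbs.
For $j\in B'$, each receives the share $1/2$ and has at most $N'+O(d^2)$ limbs.
All the multipliers of $N'$ are at most 1, and their product on the way to
$(x,x')$ is $2^{|x|}/|\cD|$. This gives $K_x$. The error made in a measure at
one step is at most twice the bound on the number of limbs in that part. It is
then multiplied by the later shares, which do not exceed the later multipliers,
so it contributes at most $2K_x$. No label tree has more than $O(N^2+d^3)$
vertices.
\end{proof}

\begin{lemma}\label{sparse}
There is a constant $C_0$ such that the following holds for large $d$. Consider
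at most $2^{\sqrt d}$ limbs, at most $c$ per site, with at most $2^{d-C_0}$
vertices in total. If all used vertices lie in $Q_A$, where $A$ contains the
axis and $|A|\le d^{2/3}$, then the limbs can be embedded completely, using
vertices of weight at most $0.9d$.
\end{lemma}
\begin{proof}
Fix a large constant $d_1$, and set aside $2^{d_1}$ coordinates outside $A$.
Let $i$ be the number of other coordinates, excluding the axis. We maintain at
most $2^{2\sqrt i}$ limbs with at most $\delta2^i$ vertices, where $\delta\le1$,
and with sites that are zero outside a set $B'$ of at most $2i^{2/3}$ of these
coordinates. Choose $C_0$ so that initially $\delta\le1/2$.

While $i\ge d_1$, choose $B$ and $\Lambda$ with $|B|+|B'|=\CL{i/2}$ and
$|\Lambda|=O(\sqrt i)$. Apply Lemma~\ref{spread} in the cube on the $i$
coordinates and the axis, where $\cD$ consists of the vectors with weight at
most $0.6|B|$. Since $|\cD|\ge(1-e^{-|B|/50})2^{|B|}$, each resulting subcube
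receives $O(i^3)$ limbs. Continue separately in each subcube, with $\FL{i/2}$
and $\Lambda$ replacing $i$ and $B'$. New vertices are nonzero on a set where
all earlier ones are zero. The value of $\delta$ grows by $2^{-\Omega(i)}$, so
it stays below 1.

When $i<d_1$, at most $2^{d_1}$ vertices remain in each subcube. Embed them by
advances, using a different reserved coordinate each time. The first round
ensures that all weights are at most $d-0.4|B|$, which is less than $0.9d$.
\end{proof}

\section{Pieces and the Hamming Code}\label{hamming}

From now on, $T$ is an equitable binary tree with $n=2^k$ vertices. We call its
partite sets parities 0 and 1, and our embedding will preserve parity. We use
positive constants $\kappa,\gamma,\theta,\eta$, each sufficiently small in
terms of $C_0$ and those before it, with $\theta$ a power of $1/2$. Asymptotic
notation refers to $k\to\infty$.

\begin{lemma}\label{pieces}
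There are a constant $m$ and a set $S\subseteq V(T)$ with $|S|\le\eta n$ such
that every component of $T-S$ has at most $m$ vertices and one or two edges to
$S$. If it has two, then the path between them has an even number of vertices,
at least $100$. In this case each of its neighbors in $S$ has exactly one
neighbor in $S$ and meets no other component with two edges to $S$.
\end{lemma}
\begin{proof}
Root $T$ at a leaf, and let $w$ be a large even constant. The vertices with at
least $w^2$ descendants form a subtree $T'$ with $O(n/w^2)$ leaves. Its vertices
of degree 2 form $O(n/w^2)$ paths. Cut each path into segments with $w$
vertices, leaving fewer than $w$ vertices over. Let $S$ consist of all vertices
of $T'$ except the internal vertices of the segments. Now $|S|=O(n/w)$, and
$m=w^3$ suffices.
\end{proof}

The components of $T-S$ are {\it pieces}, and their neighbors in $S$ are their
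{\it attachments}. Designate a first attachment of each piece; its neighbor in
the piece is the {\it root}. In a piece with two attachments, the path between
them is the {\it spine}.

A {\it floater} is a path in $T$ consisting of a leaf, or of a leaf and its
neighbor of degree 2, or of two or three vertices of degree 2 whose two outside
neighbors also have degree 2. Its outside neighbors are its {\it anchors}. We
list its vertices starting next to a {\it first anchor}.

\begin{lemma}\label{floaters}
For each parity $\eps$ there is $j_\eps\in\{0,1,2\}$ such that $T$ has at least
$n/1000$ floaters with $j_\eps+1$ vertices that start at parity $\eps$ and, if
$j_\eps>0$, at least $n/1000$ floaters with $j_\eps$ vertices that start at
parity $1-\eps$.
\end{lemma}
\begin{proof}
If $n/1000$ leaves have parity $\eps$, then let $j_\eps=0$. Otherwise, since
the degrees in that partite set sum to $n-1$, fewer than $n/1000$ of its
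vertices have degree 3. If $n/100$ leaves have parity $1-\eps$, then more than
half of them have a neighbor of degree 2, and we let $j_\eps=1$. In the
remaining case, more than $0.97n$ vertices have degree 2, and they form fewer
than $0.022n$ paths. Here $j_\eps=2$ works.
\end{proof}

Call these floaters {\it long} and {\it short} for $\eps$, respectively. Since
degrees are bounded and $\eta$ is small, we can mark $\kappa n$ floaters of each
of these at most four kinds so that, within a kind, they are at distance at
least 10 from each other, from $S$, and from the middle of every spine. We may
also require that on each spine, the anchors of marked floaters of one kind all
lie in the same half. The {\it shape} of a piece is its isomorphism type
together with its root, spine, parities, and marked floaters. There are $O(1)$
shapes.

Let $\lambda=\CL{\lg k}$, and let $\ell$ be the least power of 4 that is at
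least $\lambda^{100}$. Partition the $k$ coordinates into sets $H,L,U,U',J,X$
with
\[|H|=\ell-1,\qquad |L|=\lambda^{10},\qquad |U|=|U'|=100\lambda,\qquad
|J|=\ell^3.\]
Let $\Gamma$ be a binary vector space of size $\ell$. Name the coordinates of
$H$ by the nonzero elements of $\Gamma$, and name one coordinate of $L$ by
$0\in\Gamma$. A {\it fiber} is a translate of $Q_{H\cup\{0\}}$, and a {\it box}
is a translate of $Q_{L\cup U\cup U'}$. The {\it syndrome} $\sigma(x)$ of a
vertex is the sum of the names of its nonzero coordinates in $H$. A
{\it codeword} is a vector of $Q_H$ with syndrome 0. A {\it class} consists of
the vertices with a given syndrome and parity. Within its fiber, a vertex has
exactly one neighbor in each class of the other parity, and this matches the
two classes.

Write $\Gamma=\Gamma_1\oplus\Gamma_2$ with $|\Gamma_i|=\sqrt\ell$, and let
$Z_0=\Gamma_1\cup\Gamma_2$. The vertices of $Q_H$ with syndrome in $Z_0$ induce
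a graph with diameter $O(\ell)$. Indeed, each is within one step of a codeword.
Every codeword is a sum of $O(\ell)$ words with support $\{\xi,\xi',\xi+\xi'\}$
where $\xi,\xi'\in Z_0$, and such a word can be traversed through the syndromes
$0,\xi,\xi',0$.

\begin{definition}
A {\it slot} for a shape assigns distinct classes, of the correct parities, to
its vertices. A {\it copy} of the slot places the root at any vertex of its
class and sends each edge with syndromes $\xi$ and $\xi'$ in direction
$\xi+\xi'$. If the shape has a spine, then we require the ends of the spine to
differ by $e_0$.
\end{definition}

The copies of a slot partition its classes in every fiber. If a piece has its
first attachment at $z$, and its second (if any) at $z+e_0$, then it can occupy
any copy whose root is adjacent to $z$.

We obtain the condition on the spine as follows. Let its syndromes be
$x_1,\ldots,x_w,x'_w,\ldots,x'_1$ in order. It suffices to have $x'_i=x_i$
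except on {\it detours}. These are nonadjacent intervals $[i,i']$ with
$1<i\le i'<w$ on which $x'+x$ is constant and
\begin{equation}\label{detour}
x_{i-1}+x_{i'+1}=x_i+x'_{i'}.
\end{equation}
The two halves then use the same directions, with the first and last steps of
each detour exchanged, and the middle edge has direction 0.

If $T$ has $n_F$ pieces of shape $F$, then let $\nu_F=2\ell n_F/n$. This shape
will have $\max\{0,\FL{\nu_F-\ell^{3/4}}\}$ {\it regular} slots and
$\CL{3\ell^{3/4}}$ {\it overflow} slots. Define $\omega_\eps$ by letting
$\ell-\omega_\eps$ be the total number of vertices of parity $\eps$ in the
shapes of the regular slots. With $S_\eps$ denoting the part of $S$ with parity
$\eps$,
\begin{equation}\label{omega}
0\le\omega_\eps=2\ell|S_\eps|/n+O(\ell^{3/4})<\theta\ell.
\end{equation}

Before choosing the regular slots, we reserve room for floaters. Let
$G=G_1\oplus G_2$ be a subspace meeting $\Gamma_1$ and $\Gamma_2$ only in 0,
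where $G_f$ has basis $\alpha_f,\beta_f$. We call $f\in\{1,2\}$ a {\it family}.
For parity $\eps$ and family $f$, a {\it long berth} consists of the first
$j_\eps+1$ terms of $z,\,z+e_{\alpha_f},\,z+e_{\alpha_f}+e_{\beta_f}$, where $z$
has parity $\eps$. A {\it short berth} consists of the first $j_\eps$ terms of
$z,\,z+e_{\beta_f}$, where $z$ has parity $1-\eps$. We identify a berth with its
first vertex. A {\it system} is a choice of $f$, of $\eps$, and of long or
short; there is no short system when $j_\eps=0$.

A floater assigned to a system is {\it ready} if its anchors are embedded and,
when it has two, they differ by the same vector as the ends of a berth of the
system. A ready floater can occupy any such berth adjacent to its first anchor.

For each system we choose a set $P\subseteq\Gamma$. Independently give each
coset of $G$ that misses $Z_0$ to at most one system, with probability $\gamma$
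for each system. From each coset of $G_f$ that the system receives, put one
uniformly random element into $P$. With probability tending to 1, every system
satisfies $\gamma\ell/5\le|P|\le\gamma\ell$ and
\begin{equation}\label{triangle}
\mbox{if $\xi,\xi',\xi+\xi'\notin G_f$, then $P$ contains a translate of
$\{0,\xi,\xi'\}$.}
\end{equation}
For~(\ref{triangle}), there are $\ell/100$ independent trials, each succeeding
with probability at least $(\gamma/4)^3$. Fix such sets. The berths of the
system with syndrome in $P$ are its {\it common berths}.

A syndrome is {\it new} if nothing has yet been chosen in its coset of $G$, and
that coset misses $Z_0$. Choose new syndromes, one at a time, for a set $Z_1$
of size $\theta\ell$, for five elements $\zeta_1,\ldots,\zeta_5$, and for the
vertices of the overflow slots (taking $x'_i=x_i$ on spines). The vertices of
$Q_k$ with these syndromes or with syndromes in $Z_0$ are {\it heads}.

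Heads with syndrome $\zeta_4$ or $\zeta_5$ belong to both families. A coset of
$G$ contains at most two elements of $Z_0$; put these in one family $f$ such
that they lie in different cosets of $G_f$. All other heads belong to family 1.
In each of its families, a head starts a long berth, and the rest of that berth
is its {\it tail}. Let $g_f$ be the number of head syndromes in family $f$, so
$g_f\le2\theta\ell\le|P|/2$. Set $r_{1,\eps}=\omega_\eps+1$ and
$r_{2,\eps}=1$. For a long system let $r=r_{f,\eps}$, and for a short system
let $r=g_f-r_{f,\eps}$. Choose $r$ new syndromes for the system; its berths with
these syndromes are its {\it extra berths}.

Some regular slots will {\it release} floaters, meaning that these floaters are
left out of the slot and are ready in each copy.

\begin{lemma}\label{layout}
The regular slots can be chosen so that the following hold.

{\rm(a)} The copies of regular slots, the heads, the tails, the common berths,
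and the extra berths partition $V(Q_k)$.

{\rm(b)} The slots release $|P|+g_f$ floaters to each system. The first anchors
have the syndromes in $P$ and $g_f$ new syndromes.

{\rm(c)} At least $0.99\ell$ syndromes are {\em plain}, meaning that both of
their classes belong to regular slots that release nothing.
\end{lemma}
\begin{proof}
The shapes of the regular slots have at most $2\ell$ vertices in total and at
least $\kappa\ell$ marked floaters of each kind. At least $\kappa\ell/2$ of
these lie in slots with at most $4/\kappa$ vertices per such floater. Hence we
can greedily choose disjoint sets of slots for the systems, supplying the
floaters in (b) and having at most $100\gamma\ell/\kappa$ vertices altogether.

In these slots, delete the floaters to be released. Where one had two anchors,
join them by a path with the directions of its berth; the middle vertex of this
path, if any, receives a syndrome but occupies no class. Assign the first
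anchors as in (b). This determines the second anchors, and no anchor lies in a
common berth. Anchors on a spine all remain in one half. Make a detour at the
anchors of each floater there, putting the opposite vertices in a new coset of
$G$ and choosing new $x_{i-1},x_{i'+1}$ satisfying~(\ref{detour}). Give new
syndromes to all other vertices, with $x'_i=x_i$ elsewhere on spines. These
choices are possible because all cosets chosen so far contain at most
$\ell/100$ syndromes.

Now count classes. For given $f$ and $\eps$, the heads, tails, and common and
extra berths exceed the released floaters by $r_{f,\eps}$ long berths minus
$r_{f,\eps}$ short berths, that is, by $r_{f,\eps}$ classes of parity $\eps$.
Two classes of heads are counted in both families, so the total excess is
$\omega_\eps$. Therefore, in each parity, the number of unassigned classes
equals the number of vertices in the remaining regular slots.

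Suppose that the spines of these slots have $2w$ vertices in total. If
$w\le\ell/2$, then give each opposite pair on a spine the two classes of one
syndrome. If $w>\ell/2$, then first consider the at most $\ell/100$ syndromes
with only one unassigned class. As long as such classes remain in both
parities, place one of each on a detour with $i=i'$. More than half of the
syndromes are still wholly unassigned, so we can satisfy~(\ref{detour}).
Afterward all remaining single classes have the same parity, so by the count
enough whole syndromes remain for the other opposite pairs. In either case,
assign the remaining classes arbitrarily to the vertices off the spines,
respecting parity.
\end{proof}

In each system, match the $g_f$ new syndromes in (b) with the head syndromes of
the family. Once the regular copies are filled, each head then has its
{\it own} long floater in that family, namely the one in the matched class
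whose first anchor is adjacent to the head. If its tail is nonempty, then it
likewise has its own short floater, whose first anchor is adjacent to the start
of the tail. A common berth $z$ is adjacent to the first anchors of exactly
$g_f$ such floaters of its system. Call their heads the {\it heads seen by
$z$}. They have distinct syndromes, and each differs from $z$ in at most three
coordinates, all in $H$, that depend only on the two classes.

\section{The Far Corner}\label{corner}

Set
\[h=\ell^2,\qquad s=\ell^4,\qquad t=\ell^9,\qquad a=\ell^{20},\qquad
b=\ell^{21},\qquad M=2^{s^2}.\]
Choose $D_0\subseteq J$ of size $100h$, and choose disjoint subsets
$D_1,\ldots,D_9,E$ of $X$ with $|D_i|=2b$ and $|E|=20t^2$. Let
$D=D_0\cup\cdots\cup D_9$. Among the vertices with at most $s$ zeros in $X-E$,
{\it layer} $i$ consists of those with exactly $i$ zeros in $E$. A vertex is
{\it far} if it lies in one of the layers $0,\ldots,s$. These are the vertices
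that we cannot reach by Lemma~\ref{spread}.

\begin{lemma}\label{forest}
There is a set $\cF$ of at most $M$ vertices, consisting of the far vertices
and, in each fiber of layer $s+1$, the copies of at most two regular slots that
release nothing. There is also a rooted forest $\Phi\subseteq Q_k$ containing
$\cF$ such that the following hold.

{\rm(a)} The leaves of $\Phi$ are its vertices in layer $t$, and they have
distinct projections on $E$. Every other vertex has three children, one of them
designated first.

{\rm(b)} Every vertex of $\Phi$ outside $\cF$ has syndrome in $Z_0$.

{\rm(c)} A step to a child either changes a $1$ to $0$ in $E$ or changes a
coordinate of $H$. A descending path has $O(\ell)$ steps in $H$. The path of
first children from a vertex in a layer at most $s-\ell$ only changes $1$s to
$0$s, and its end is zero on $H$.
\end{lemma}
\begin{proof}
Reserve disjoint sets of $10t$ coordinates in $E$: a set $E_\xi$ for each
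$\xi\in\Gamma$, a set $E^i$ for each $i$ with $s+2\le i\le t$, and one spare
set. Let $\sigma'(x)$ be the sum of those $\xi$ such that $x$ has an odd number
of zeros in $E_\xi$.

Suppose that a reserved set is prescribed for each vertex of a layer before
$t$. We can give each vertex three children in the next layer, using directions
in its set, so that all these children are distinct even after one given
coordinate of $H$ is ignored. This follows from Hall's Theorem, since each
vertex has at least $9t$ choices and each target has at most $2t$ possible
parents. We choose children this way, layer by layer, subject to the following
rules.

Associate the layers $s-\ell+1,\ldots,s-1$ with the coordinates $j$ of $H$. The
vertices entering the layer for $j$ are chosen distinct even when $j$ is
ignored. If such a vertex $x$ has a 1 in coordinate $j$, then its first child
is $x+e_j$.

The vertices $x$ entering layers $s$ and $s+1$ are chosen with
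$\sigma'(x)=\sigma(x)$. Thus all vertices entering one fiber there have the same
syndrome. In a fiber of layer $s$, give each syndrome that is neither plain nor
in $Z_0$ three private plain syndromes different from the value of $\sigma'$.
Vertices with the former syndromes take their children in the same fiber, with
the latter syndromes. Hence only plain syndromes and syndromes in $Z_0$ enter
layer $s+1$.

If $\sigma'$ is plain on a fiber of layer $s+1$, then add to $\cF$ the copies in
that fiber of the at most two slots using that syndrome. Give each syndrome of
these slots three private syndromes in $Z_0$, and use them for children in the
same fiber. Now only syndromes in $Z_0$ leave layer $s+1$.

The layers through $s+1$ have at most $M$ vertices. Give the vertices of $\Phi$
in layer $s+1$ with syndrome in $Z_0$ distinct binary names, with bits indexed
by $s+2,\ldots,t$. A descendant enters layer $i$ using $E^i$ or the spare set,
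whichever makes the parity of its number of zeros in $E^i$ equal to bit $i$ of
the name. Leaves with different names differ on $E$, and leaves with the same
name agree outside $E$. This completes (a).
\end{proof}

For $x\in Q_D$ and a leaf $q$ of $\Phi$, the {\it route} from $x$ to $q$ first
changes the necessary coordinates of $E$, one at a time. It next follows a
shortest path in $Q_H$ through syndromes in $Z_0$. It then changes the
necessary coordinates of $L\cup U\cup U'$, and finally the others. For
$z\in\cF$, take the route to the end of the path of first children from $z$,
and follow that path back to $z$. Let $\len(x,z)$ be the total length. With $d$
denoting distance,
\begin{equation}\label{length}
\len(x,z)=d(x,z)\mbox{ if $z$ is in a layer at most $s-\ell$, and always }
\len(x,z)=d(x,z)+O(\ell).
\end{equation}

We must find paths in $T$ that are this long. The {\it core} of $T$ is the
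subtree formed by the edges whose deletion leaves two components with more than
$2^{k-h}$ vertices each. It has at most $2^h$ leaves. The components left by
deleting the core are {\it hubs}, rooted next to the core. Each hub has at most
$2^{k-h}$ vertices, and each leaf of the core is adjacent to a hub with at
least $2^{k-h-1}$ vertices. {\it Depth} is measured from the root of a hub.

A {\it twig} is a maximal subtree of a hub that consists of a vertex and all
its descendants and has at most $2^{k-a}$ vertices. Its {\it entries} are its
vertices at depth $b$, or its root if the root is deeper than $b$. Given
positions $\phi(v)\in Q_D$ for the entries, a twig {\it reaches} $z\in\cF$ if
some entry $v$ has a descendant at distance $\len(\phi(v),z)$.

\begin{lemma}\label{reach}
Suppose that all hubs have depth less than $2^{2a}$. We can choose at most
eight hubs and embed in $Q_{D_0}$ the subtree connecting their roots, except
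possibly for one subpath whose two outside neighbors are sent to adjacent
vertices. We can extend this to an embedding in $Q_D$ of the paths to all
entries of these hubs, with no further vertex in $Q_{D_0}$, so that every
$z\in\cF$ is reached by more than $M$ twigs, with at most two exceptions. Each
exception lies in layer $0$ and is reached by some twig. If there are two, then
they differ in one coordinate, which lies in $D_0$.
\end{lemma}
\begin{proof}
In each hub, the vertices outside twigs form a tree with at most $2^a$
childless vertices. Hence there are at most $2^{3a}$ such vertices outside
twigs and at most $2^{3a}+1$ twigs. Call a twig {\it big} if it has at least
$2^{k-5a}$ vertices.

Fix a parity $\eps$. For each hub $i$ with at least $2^{k-a/2}$ vertices of that
parity, let $\rho_i$ be the largest number such that at least $2^{k-a/2}$ of
them have depth at least $\rho_i$. Choose one such vertex $v_i$ at depth
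$\rho_i$, and let $u_i$ be the root. More than $M$ big twigs of this hub contain
a vertex at depth at least $\rho_i$.

\step{Choosing hubs} If the core has diameter at least $10h$, then choose hubs
with at least $2^{k-h-1}$ vertices at the ends of a longest path in it. For both
parities they satisfy $\rho_i\ge k-2h$, since each partite set of a binary tree
with at least two vertices contains at least a quarter of them. Shorten the
path between their roots to length $10h$ or $10h+1$ by replacing an even number
of consecutive internal vertices with an edge. Embed it with distinct
directions in $D_0$. Then
\begin{equation}\label{pair}
\rho_1+\rho_2+d(\phi(u_1),\phi(u_2))\ge2k-2.
\end{equation}

Otherwise there are at most $2^{2h}$ hubs, and we choose hubs separately for
each parity. If two vertices $v_i$ are at distance at least $2k-2$, then choose
their hubs. If not, then all distances between them are at most $2k-4$, so some
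vertex $w$ is within distance $k-2$ of them all. Ignoring the at most one hub
containing $w$, we see that all but $o(n)$ vertices of parity $\eps$ are within
distance $k-2$ of $w$. At most $3\cdot2^{j-1}$ vertices have distance $j$ from
$w$, for $j\ge1$. Hence the distances from $w$ to parity $\eps$ are congruent
to $k$ modulo 2, and each of three branches at $w$ has $(1-o(1))2^{k-3}$
vertices at distance $k-2$. In particular, $w$ is in the core, and each branch
contains a hub with $d(w,v_i)=k-2$. Choose three such hubs, one in each branch.

In this last case call the parity {\it tight}. The same bounds allow at most
$2^{k-1}-1$ vertices of parity $\eps$ within distance $k-2$ of $w$. Since $T$ is
equitable, some vertex has distance $k$ from $w$. Choose its hub as well. Embed
the subtree connecting the roots of all chosen hubs with distinct directions in
$D_0$. A pair chosen for a parity that is not tight satisfies~(\ref{pair}).

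Number the chosen hubs, and embed the first $b$ levels of hub $i$ using $D_i$.
Each level has two coordinates of its own, and siblings use different ones.
Below each vertex of depth $b$, embed the paths to deeper entries using $D_9$
and Lemma~\ref{online}. A big twig whose root is deeper than $b$ reaches every
$z\in\cF$: it has height at least $k-5a-1$, while the image of its root is
within distance $k-b+s$ of $z$.

\step{Reaching $\cF$} Let $z\in\cF$ have parity $\eps$, and let $\bar z$ be its
antipode. Let $R_i$ be the maximum of $b+\len(\phi(v),z)$ over the vertices $v$
at depth $b$ in hub $i$. If $R_i\le\rho_i$, then more than $M$ twigs reach $z$.
Otherwise $R_i\ge\rho_i+2$, by parity. If $\bar z$ has $b_i$ 1s in $D_i$, then
\[R_i\le k-d(\phi(u_i),\bar z)+2b_i,\]
apart from the error in~(\ref{length}). For two hubs, let $y$ be the number of
coordinates outside $D_i\cup D_j$ where $\bar z$ differs from both $\phi(u_i)$
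and $\phi(u_j)$. Summing gives
\[R_i+R_j\le2k-d(\phi(u_i),\phi(u_j))-2y.\]
The error $O(\ell)$ is present only when $y>s-\ell$, and then it is dominated
by $2y$. Thus one hub of a pair satisfying~(\ref{pair}) has $R_i\le\rho_i$.

For a tight parity, all three hubs can fail only if $y=0$ for each pair of
them. Then $\bar z$ is the coordinatewise majority of the images of their
roots, which is $\phi(w)$. So the only exception is the antipode $z$ of
$\phi(w)$. Take the vertex $v$ at depth $b$ on the chosen path of length $k$
from $w$. If $v$ lies in a twig, then this twig reaches $z$, because
$d(\phi(v),z)=k-d(w,v)$. Otherwise $v$ has more than $2^{k-a}$ descendants, so a
big twig lies below it, and this twig reaches $z$.

Finally, suppose that both parities are tight, with centers $w$ and $w'$. Each
branch at $w$ has $\Omega(n)$ vertices at distance $k-3$ from $w$, and almost
all of them are within distance $k-2$ of $w'$. Since $w$ and $w'$ have opposite
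parities, they are adjacent.
\end{proof}

\begin{proposition}\label{cover}
There is a partial embedding of $T$ with the following properties.

{\rm(a)} It covers $\cF$, and all other used vertices have syndrome in
$Z_0\cup\{\zeta_2,\zeta_3\}$. Those with syndrome in $Z_0$ that are zero on $X$
lie in $Q_{D_0}$.

{\rm(b)} It embeds at most $2^{k-h+4}$ vertices. For some axis in $D_0$, the
rest of $T$ consists of $O(h)$ limbs with sites in $Q_{D_0}$.

{\rm(c)} All but $2^{o(k)}$ boxes contain at most $k$ used vertices.
\end{proposition}
\begin{proof}
Process the vertices $z$ of $\cF$, taking ancestors in $\Phi$ before
descendants. If $z$ is unused, then we lay a path of $T$ through it as described
below. After that, as long as some vertex of $T$ lies on a nonleaf of $\Phi$ and
has unembedded neighbors, place them on unused children. With this rule, an
unprocessed unused vertex has no used descendants.

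Suppose first that Lemma~\ref{reach} applies. Keep its embedding in $Q_{D_0}$,
and process any exceptions first. For $z$, take a twig that reaches it and has
not been taken before. Embed the path to the appropriate entry as in that
lemma. Continue down the twig along the route and up the path of first children
to $z$. If the two exceptions need the same twig, then go to the one nearer to
the image of the root of its hub, and take one more step to the other. The twig
has a path long enough, since it reaches the farther one.

Suppose instead that some hub has a path of length $2^{2a}$ from its root. Some
segment of this path with $5kM$ vertices has at most $2^{k-a}$ vertices in its
side branches. Put the root in $Q_{D_0}$, and lay the path up to that segment
along a spanning path of a translate of $Q_{D_9}$. For each $z$, leave the
current vertex of this spanning path by the route and the path of first
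children to $z$. Descend through another child of $z$ to a leaf of $\Phi$,
return by a route to the next vertex of the spanning path, and take one more
step along it. Each excursion has length at most $3k$, so the segment suffices.

In both cases, different routes have different starts and different ends. Until
a route has finished changing $E$, its projection on $D$ identifies it, and it
has more than $t$ zeros in $E$. Afterward it lies in the subcube where $E$
agrees with its last vertex. That subcube contains no other vertex of $\Phi$
and no part of another route. Thus the map is injective.

Only pendant subtrees of the chosen hubs remain unembedded within them. Those
attached at leaves of $\Phi$, or to routes after $E$ is finished, have at most
$2^{k-a}$ vertices. We give the vertices of attachment disjoint subcubes, each
containing no other used vertex. Fixing $E\cup H\cup L\cup U\cup U'$ separates
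all of them except those on the last part of one route. That part uses distinct
directions, so we can separate its vertices by fixing the direction of its
middle edge and continuing in each half. This fixes at most $\lambda+1$ further
coordinates for each vertex. Since $a$ is much larger than the number of fixed
coordinates, Lemma~\ref{sparse} embeds these subtrees in their subcubes. The
subcubes avoid $\cF$, and their syndromes lie in $Z_0$. A box meets at most $k$
of them, each in one vertex.

The other pendant subtrees in the chosen hubs are attached at fewer than
$2^{3a}$ vertices of $Q_{D\cup E}$. Advance each in direction $\zeta_2$ or
$\zeta_3$, using different directions at a common vertex. Apply
Lemma~\ref{sparse} in the two resulting translates of $Q_{J\cup X}$. These
subtrees have at most $2^{k-h+3}$ vertices, and $h$ is much larger than
$k-|J\cup X|$. The bound on weights keeps them out of $\cF$, and a box meets
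each translate in at most one vertex. All vertices of the chosen hubs are now
embedded. The subtree in $Q_{D_0}$ gives (b), where the axis is the direction
bridging the omitted subpath, if there is one. Apart from the vertices placed
by Lemma~\ref{sparse}, we used only $2^{o(k)}$ vertices, which gives (c).
\end{proof}

\section{Placing the Pieces}\label{rest}

Let $\cD$ be the set of projections on $X$ of the vertices that are not far.
This is a down-set containing all but $2^{o(k)}$ vectors of $Q_X$, and each of
its members has more than $s$ zeros. A {\it cell} is a translate of $Q_L$ that
is not far and has syndrome in $Z_1$. We index cells by $(y,u,u',x)$, where
$y\in Q_H$, $u\in Q_U$, $u'\in Q_{U'}$, and $x\in\cD\times Q_J$.

We will divide the remaining limbs equally among the cells and embed $S$ there.
Lemma~\ref{sparse} gives no control of positions within a cell, so we also
arrange to translate the results. The construction depends on vectors of even
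weight
\[\tau(\xi,u)\in Q_L,\qquad \upsilon(y,u',x)\in Q_U,\qquad
\chi(u')\in Q_{H\cup\{0\}},\]
where $\xi\in Z_1$ and $\chi(u')$ has syndrome 0. We choose them afterward. The
measures count the two partite sets, the sets $S_\eps$, and the roots of the
pieces of each shape.

\step{Step 1: Forming groups} Apply Lemma~\ref{move} with one group for each
$(y,u,u')$, using $O(\ell^2)$ label coordinates in $J-D_0$. Let $y^-$ be the
neighbor of $y$ in $Q_H$ with syndrome $\zeta_1$. Move the group by
\[y^-+u+u'+\tau(\sigma(y),u)+\chi(u'),\]
along a walk of length $O(\ell)$ whose syndromes lie in $Z_0$ until the last
step. Padding with pairs of steps in direction 0 makes the length independent
of $\tau$ and $\chi$. At most $2^{\ell^2}$ vertices are embedded, and at most
$2^{\ell^2}$ limbs result. By Proposition~\ref{cover}(a), there is no collision
with earlier vertices. We describe the next steps relative to the displacement
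of the group, making the same choices for all $\tau$ and $\chi$.

\step{Step 2: Changing the axis} Choose a new axis $i\in L-\{0\}$ and a
coordinate $j\in J$ not yet used. For each unembedded component joined to both
vertices $v,v'$ of an old site, let $v,v_1,\ldots,v_w,v'$ be the path through
it. Put $v_1$ and $v_w$ at $\phi(v)+e_j$ and $\phi(v')+e_j$. If $w>2$, then put
$v_2$ and $v_3$ at $\phi(v_1)+e_i$ and $\phi(v_w)+e_i$. Every unembedded
component is now a limb for the new axis.

\step{Step 3: Spreading} Apply Lemma~\ref{spread} to each group with $B=X$ and
$B'=\varnothing$, using $O(\ell^2)$ new label coordinates in $J$. Since
$2^{|x|}/|\cD|\le2^{-s}$, each member of $\cD$ receives $O(k^3)$ limbs. Apply
the lemma again to each of these sets with $B=\varnothing$ and $B'=J$, using
$O(\lambda)$ label coordinates in $L-\{0,i\}$. Each $x\in\cD\times Q_J$
receives $O(k^6)$ limbs of the group.

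\step{Step 4: Entering the cells} For each group and each $x$, apply
Lemma~\ref{move} with $g=1$, using $O(\lambda^2)$ new label coordinates in
$L-\{0,i\}$. Move by $\upsilon(y,u',x)$ in exactly $|U|$ steps, and then by
$y+y^-$ in one step. Every cell receives exactly one set of limbs, and this set
has $2^{O(\lambda^2)}$ members.

Let $L'$ consist of $0$, $i$, and the label coordinates in $L$. We will choose
the vectors $\tau(\xi,u)$ to be distinct outside $L'$. This prevents collisions
between groups in Steps 2--4: two groups with the same $u'$ and the same $y^-$
have different pairs $(\sigma(y),u)$, and no group changes $L-L'$.

\step{Step 5: Embedding within a cell} Discard every piece within distance 2 of
an embedded vertex, and then every piece with a spine that shares an attachment
with a discarded piece. If the path between the two joining edges of a limb
passes through an odd number of remaining pieces, then discard one of those.
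Discarded pieces will be embedded together with $S$; the others are
{\it kept}. Each limb meets $O(1)$ discarded pieces.

Delete the kept pieces, identifying the two attachments of each that has a
spine. By Lemma~\ref{pieces}, the degrees remain at most 3, and we still have
limbs. By the estimate below, those in one cell have at most
$(2\eta/\theta)2^{|L|}$ vertices. Embed them by Lemma~\ref{sparse}, using the
coordinates $L-\{0\}$. Then separate the identified attachments, letting
coordinate 0 change whenever a kept spine is crossed. This is consistent
because the path between two joining edges crosses an even number of kept
spines. The two attachments of a kept piece now differ by $e_0$.

\smallskip
Proposition~\ref{cover}(b) and the error bounds in Lemmas~\ref{move}
and~\ref{spread} show that, for a measure with total $\mu$ on $T$, each cell
receives
\begin{equation}\label{share}
\Bigl(\frac{\mu}{\theta n}+O(k^{-100})\Bigr)2^{|L|}.
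\end{equation}
With $\mu=n_F$, this also estimates the number of kept pieces of shape $F$
attached in the cell. With $\mu=|S_\eps|$, it estimates the number of used
vertices of parity $\eps$ there. Changing $\tau$, $\upsilon$, or $\chi$ only
translates the contents of cells.

\begin{proposition}\label{place}
The partial embedding in Proposition~\ref{cover} extends so that every regular
copy outside $\cF$ is occupied by a piece, only the floaters released by these
copies are unembedded, and all other used vertices outside $\cF$ are heads with
syndromes other than $\zeta_4$ and $\zeta_5$.

Moreover, for each system, the number of used heads seen by a common berth that
is not far is $r_{f,\eps}-1+O(\ell^{3/4})$. In all but $2^{o(k)}$ boxes
containing such berths, its average is $r_{f,\eps}-1+O(k^{-20})$.
\end{proposition}
\begin{proof}
First set $\chi=0$ and choose the vectors $\tau(\xi,u)$ independently and
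uniformly. At a vertex $z$ in a cell, consider either the number of kept pieces
of shape $F$ with first attachment at $z$ or the indicator that $z$ is used.
Assume that $z$ has the relevant parity, and let $\mu$ be $n_F$ or $|S_\eps|$,
respectively. For fixed $\tau$, the mean of this quantity over a uniformly
random $\upsilon$ is an average of $2^{|U|-1}$ terms in $[0,3]$, one for each
group that can arrive in that cell. These terms depend on different vectors
$\tau(\xi,u)$. By~(\ref{share}), each has expectation
$2\mu/(\theta n)+O(k^{-100})$. By Hoeffding's inequality and a union bound over
$z$, we can fix $\tau$ so that all these means are $2\mu/(\theta n)+O(k^{-2})$
and the vectors $\tau(\xi,u)$ are distinct outside $L'$.

Next choose the vectors $\upsilon(y,u',x)$ independently and uniformly. The
root of a copy of a slot for $F$ that is not far has $\theta\ell$ neighbors in
cells, with different values of $y$. Hence the number of kept pieces of shape
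$F$ whose first attachment is adjacent to it is a sum of $\theta\ell$ bounded
independent variables, with mean $\nu_F+o(1)$. Similarly, the number of used
heads with syndrome in $Z_1$ seen by a common berth of family 1 has mean
$2\ell|S_\eps|/n+o(1)$. Each sum deviates by more than $\ell^{2/3}$ with
probability $\exp(-\Omega(\ell^{1/3}))$. Each such event shares variables with
$O(\ell^42^{|L|+|U|})$ others. By the Local Lemma, we can fix $\upsilon$ so that
none occurs.

Join each kept piece to the copies outside $\cF$, regular or overflow, that
have its shape and have root adjacent to its first attachment. For shape $F$,
every copy has degree within $\ell^{3/4}$ of $\nu_F$. A piece is adjacent to one
copy of each slot for $F$, apart from at most two slots lost to $\cF$. Its
degree therefore exceeds $\nu_F+\ell^{3/4}$, so some matching covers all kept
pieces. If $F$ has regular slots, then a piece is adjacent to at most
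$\nu_F-\ell^{3/4}$ regular copies, so some matching covers all regular copies
outside $\cF$. By the Mendelsohn--Dulmage Theorem~\cite{MD}, one matching covers
both sets. Place the pieces accordingly. Since there are $O(\ell^{3/4})$ head
syndromes outside $Z_1$, the pointwise estimate follows from~(\ref{omega}).

Finally, choose the vectors $\chi(u')$ independently and uniformly, and
translate the placed pieces along with their attachments. These translations
preserve fibers and classes, so everything proved so far remains true. Consider
a subcube in which $u'$ and $x$ are fixed and that misses $\cF$.
By~(\ref{share}), the number of vertices of parity $\eps$ sent to its cells is
$\ell+O(k^{-90})$ times the size of a class in this subcube. The regular copies,
with their floaters, account for $\ell-\omega_\eps$ times that size. The other
vertices lie on heads of family 1 in the subcube.

Translation by $\chi(u')$ makes each vertex uniform in its class within its
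fiber. Therefore, over the common berths of family 1 in a given box with a
given $u'$, the average number of these other vertices seen has expectation
$\omega_\eps+O(k^{-90})$. It lies in $[0,\ell]$, and the $2^{|U'|}\ge k^{100}$
values of $u'$ give independent variables. By Hoeffding's inequality, we can fix
$\chi$ so that the average is $\omega_\eps+O(k^{-20})$ in every such box outside
the layers $0,\ldots,s+1$.

It remains to account for the heads used outside cells before Step 5. Step 1
uses $2^{o(k)}$ vertices. In any box, the vertices with syndrome $\zeta_1$ used
in Steps 2--4 have at most $\ell2^{|U|+|L'|}$ projections on $L$, so they fill a
fraction less than $k^{-100}$ of it. Proposition~\ref{cover}(c) handles the
rest.
\end{proof}

\section{The Final Matching}\label{match}

In this section we ignore the far vertices, which are already covered. Let $n'$
be the number of remaining vertices in a class. For family $f$, the
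{\it sector} of a vertex is its projection on the three coordinates
$G_f-\{0\}$. Our floaters will not move in these directions, so each sector
must be treated separately.

For a system and a sector, let $\cG$ be the subgraph of $Q_k$ induced by the
remaining vertices that lie in the sector and have syndrome in $P$. One partite
set consists of common berths. By Lemma~\ref{layout}(b), the other consists of
first anchors of ready floaters of the system.

\begin{lemma}\label{expand}
If $W$ contains at most half the vertices of $\cG$, then
$|\partial W|\ge|W|/\ell^3$ in $\cG$. If $|W|\le2^{k/2}$, then
$|\partial W|\ge k|W|/3$.
\end{lemma}
\begin{proof}
We have $\cG=\cP\,\Box\,\Omega$, where $\cP\subseteq Q_H$ and $\Omega$ is the
cube on the other coordinates with its far vertices deleted. At most $M$
vertices were deleted, and each remaining vertex lost at most $2s+1$ neighbors.
Thus $\cG$ has minimum degree $k-o(k)$, and the second claim follows from
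Harper's bound on induced edges. Likewise,~(\ref{iso}) gives
$|\partial Y|\ge|Y|/2$ in $\Omega$ for each set $Y$ with at most half its
vertices.

The codewords that vanish on $G_f-\{0\}$ act on $\cP$ by translation, with $|P|$
orbits. Each is a sum of $O(\ell)$ such words of weight 3. To see this, note
that a word of weight at least 5 has two coordinates whose sum is outside $G_f$,
so adding a word of weight 3 reduces its weight. For a word with support
$\{\xi_1,\ldots,\xi_4\}$, choose $x_0$ so that all the sums
$x_i=x_0+\xi_1+\cdots+\xi_i$ lie outside $G_f$, and add the four words with
support $\{x_{i-1},\xi_i,x_i\}$.

Any two syndromes of $P$ are joined by a step within the sector.
By~(\ref{triangle}), we can therefore add any such word of weight 3 in at most
five steps, so $\cP$ has diameter $O(\ell)$. Choose shortest paths for all
ordered pairs of vertices, consistently with the translations. Each edge lies
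on $O(\ell^2|V(\cP)|)$ of these paths.

Hence both factors satisfy $|\partial Y|\ge\alpha|Y|\,|V-Y|/|V|$ for all sets
$Y$, where $V$ is the vertex set and $1/\alpha=O(\ell^2)$. The same inequality
holds in the product: count the pairs $(x,y)\in Y$ and $(x',y')\notin Y$
according to whether $(x',y)\in Y$. This yields the first claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Begin with the partial embedding from Proposition~\ref{place}. Assign each
unused head to one of its families, initially giving syndrome $\zeta_4$ to
family 1 and $\zeta_5$ to family 2. If a head is assigned to family $f$, then
its own long floater in that family fills the head and its tail. Every other
nonempty tail is filled by the corresponding own short floater. The own
floaters not placed in this way are {\it loose}.

For a common berth $z$ of a system, define $\delta(z)$ by letting
$r+|P|\delta(z)$ be the number of loose floaters of the system whose first
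anchors are adjacent to $z$. By Proposition~\ref{place} and the definition of
$r$, we have $\delta(z)=O(\ell^{-1/4})$, and $\delta$ has average $O(k^{-20})$
in all but $2^{o(k)}$ boxes.

\step{Balancing the sectors} Fix $\eps$. For each family and sector, let the
{\it surplus} be the number of loose long floaters minus $r_{f,\eps}n'/8$. The
codewords project onto all patterns on any six coordinates of $H$, so each
class is equally divided among the 64 pairs consisting of a sector for each
family. Thus the surplus is the sum of $\delta$ over the common long berths of
the sector, and it is $O(k^{-20}n)$.

The 16 surpluses sum to zero. Indeed, $T$ has $\ell n'$ vertices of parity
$\eps$ that are not on far vertices. The regular copies, with their floaters,
account for $(\ell-\omega_\eps)n'$ of them; this includes the copies covered as
part of $\cF$. Hence exactly $\omega_\eps n'$ heads of parity $\eps$ are used.
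Each leaves one long floater loose, as does each of the $2n'$ heads belonging to
both families.

Reassigning a head with syndrome $\zeta_4$ or $\zeta_5$ transfers a unit of
surplus between its sectors in the two families. Transfers in both directions
are available for every pair of sectors. Thus $O(k^{-20}n)$ reassignments make
all surpluses zero. Spread those of each type evenly over the available boxes.
Each head leaves exactly one of its own floaters loose in each family when
$j_\eps>0$, so the short systems are now balanced as well. Extend $\delta$ by 0
to the anchors in $\cG$. For every system and sector we now have
\begin{equation}\label{errors}
\delta(V(\cG))=0,\qquad \delta(z)=O(\ell^{-1/4}),\qquad
|\delta(Q)|\le k^{-10}|Q|
\end{equation}
for all $z$ and all but $2^{o(k)}$ boxes $Q\subseteq V(\cG)$, where $\delta$ of
a set denotes the sum over it.

\step{Applying Hall's Theorem} Fix a system and a sector. The numbers of
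unplaced floaters and of common and extra berths are equal. Join each floater
to the berths adjacent to its first anchor. We weight these edges so that each
floater has total weight 1.

Put weight $1/|P|$ on each edge from a loose floater to a common berth, and on
each edge from a floater anchored in $\cG$ to an extra berth. Let
$q=|L\cup U\cup U'|$. Give every edge of $\cG$ weight $1/(8k)$, and add $1/(8q)$
if it lies in a box. Then increase the weights in direction 0 until every
vertex has total weight $1-r/|P|$ within $\cG$. This is possible because
$r\le|P|/2$ and translation by $e_0$ is an automorphism of $\cG$. All other
edges have weight 0. Each extra berth receives weight 1, and each common berth
$z$ receives weight $1+\delta(z)$.

Let $w$ denote weight. We claim that $|\delta(W)|\le w(\partial W)$ for all
$W\subseteq V(\cG)$, where the boundary is taken in $\cG$. Since $\delta$ sums
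to zero, we may assume that $W$ contains at most half the vertices. The
exceptional boxes contribute $O(\ell^{-1/4})\min\{|W|,2^{o(k)}\}$, which is
$o(w(\partial W))$ by Lemma~\ref{expand}. For any other box $Q$,
(\ref{errors}) gives
\[|\delta(W\cap Q)|\le O(\ell^{-1/4})\min\{|W\cap Q|,|Q-W|\}
+2k^{-10}|W\cap Q|.\]
By~(\ref{iso}), the minimum is at most the number of edges of $\partial W$ in
$Q$. These have weight at least $1/(8q)$, and $q=o(\ell^{1/4})$. Hence the first
terms sum to $o(w(\partial W))$. So do the second terms, since
$w(\partial W)\ge|W|/(8k\ell^3)$. This proves the claim.

Now let $Y$ be a set of berths, and let $W=(Y\cup N(Y))\cap V(\cG)$, identifying
floaters with their first anchors. Each edge of $\partial W$ joins a floater in
$N(Y)$ to a berth outside $Y$. Summing the weights at $N(Y)$ gives
\[|N(Y)|\ge|Y|+\delta(W)+w(\partial W)\ge|Y|.\]
By Hall's Theorem, the floaters can be matched to the berths. Place them
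accordingly in every system and sector. All floaters are ready, and the berths
are disjoint and unused by Lemma~\ref{layout}(a), so this completes the
embedding of $T$ in $Q_k$.
\end{proof}

\section{Open Problems}

Our proof requires $k$ to be enormous, and we have not estimated the threshold.
The remaining cases of Havel's conjecture are finite in number but far beyond
the reach of computation.

\begin{question}
Does Theorem~\ref{main} hold for every $k$?
\end{question}

Theorem~\ref{main} fails for maximum degree 4. There are rooted trees with
$2^{k-1}$ vertices, at most three children per vertex, and height
$k/\lg3+O(1)$. Joining the roots of two copies gives an equitable tree whose
radius is less than $k$, so it cannot span $Q_k$. This suggests asking whether
distance is the only new obstruction.

\begin{question}
Let $T$ be an equitable tree with $2^k$ vertices and maximum degree 4. Suppose
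that for each vertex $v$ and each $i$, the number of vertices whose distance
from $v$ lies in $\{i,i-2,i-4,\ldots\}$ is at most the corresponding number in
$Q_k$. For large $k$, must $T$ span $Q_k$?
\end{question}

Finally, Corollary~\ref{formula} leaves open the complexity question
of~\cite{BMWW} for larger degrees.

\begin{question}
For fixed $D\ge4$, can $p(T)$ be computed in polynomial time on trees with
maximum degree $D$?
\end{question}

\begin{thebibliography}{99}
\small
\bibitem{AS} N. Alon and J. H. Spencer, {\it The Probabilistic Method}, 4th ed.,
Wiley, 2016.

\bibitem{BMUW} S. Bezrukov, B. Monien, W. Unger, and G. Wechsung, Embedding
ladders and caterpillars into the hypercube, {\it Discrete Appl. Math.} 83
(1998), 21--29.

\bibitem{BCLR} S. N. Bhatt, F. R. K. Chung, F. T. Leighton, and A. L. Rosenberg,
Efficient embeddings of trees in hypercubes, {\it SIAM J. Comput.} 21 (1992),
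151--162.

\bibitem{BMWW} D. P. Bunde, K. Milans, D. B. West, and H. Wu, Parity
edge-coloring of graphs, arXiv:math/0602341 (2006).

\bibitem{FP} J. Friedman and N. Pippenger, Expanding graphs contain all small
trees, {\it Combinatorica} 7 (1987), 71--76.

\bibitem{Har} L. H. Harper, Optimal assignments of numbers to vertices,
{\it J. Soc. Indust. Appl. Math.} 12 (1964), 131--135.

\bibitem{Havel} I. Havel, On Hamiltonian circuits and spanning trees of
hypercubes, {\it \v{C}asopis P\v{e}st. Mat.} 109 (1984), 135--152.

\bibitem{HL} I. Havel and P. Liebl, One-legged caterpillars span hypercubes,
{\it J. Graph Theory} 10 (1986), 69--77.

\bibitem{HM} I. Havel and J. Mor\'avek, $B$-valuations of graphs,
{\it Czechoslovak Math. J.} 22 (1972), 338--351.

\bibitem{Kri} M. Krivelevich, Embedding spanning trees in random graphs,
{\it SIAM J. Discrete Math.} 24 (2010), 1495--1500.

\bibitem{MD} N. S. Mendelsohn and A. L. Dulmage, Some generalizations of the
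problem of distinct representatives, {\it Canad. J. Math.} 10 (1958), 230--241.

\bibitem{MS} B. Monien and I. H. Sudborough, Simulating binary trees on
hypercubes, in {\it VLSI Algorithms and Architectures}, Lecture Notes in
Comput. Sci. 319, Springer, 1988, 170--180.

\bibitem{RS} R. Rajdeepak and V. Sunitha, Embedding perfectly balanced
2-caterpillar into its optimal hypercube, arXiv:2110.06165 (2021).

\bibitem{RRS} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, A Dirac-type theorem
for 3-uniform hypergraphs, {\it Combin. Probab. Comput.} 15 (2006), 229--251.

\bibitem{Wag} A. S. Wagner, Embedding arbitrary binary trees in a hypercube,
{\it J. Parallel Distrib. Comput.} 7 (1989), 503--520.

\bibitem{WC} A. Wagner and D. G. Corneil, Embedding trees in a hypercube is
NP-complete, {\it SIAM J. Comput.} 19 (1990), 570--590.
\end{thebibliography}

\end{document}
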